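\documentclass[12pt]{amsart}
\usepackage{amsmath,amsfonts,amssymb}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\newtheorem{question}[theorem]{Question}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\eps}{\varepsilon}
\newcommand{\spr}{\operatorname{sp}}
\newcommand{\sgn}{\operatorname{sgn}}

\begin{document}

\title{Large roots of Alexander polynomials of knots and links}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Friedl and Vidussi attached to each link a sequence of products of twisted Alexander polynomials, and showed that it detects the unknot and the Hopf link. We prove that this sequence determines a knot up to finitely many possibilities if and only if the knot is fibered. The main step is a quantitative form of the theorem of Liu and Hadari on homological eigenvalues: for a surface homeomorphism of dilatation $\lambda$, the supremum of the homological spectral radii of its lifts to finite covers is at least $\sqrt{\lambda}$. We also give arbitrarily many prime fibered knots with distinct groups and the same sequence.
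\end{abstract}
\maketitle

\section{The invariants and the main results}

Write $X(L)$ for the exterior of an oriented link $L\subset S^3$ with $m$ components. A homomorphism $\alpha:\pi_1X(L)\to S_k$ makes $\Z^k$ into a permutation module. The twisted Alexander polynomial $\Delta_L^\alpha$ is the order of the module $H_1(X(L);\Z^k[t_1^{\pm1},\dots,t_m^{\pm1}])$, where the variables correspond to the meridians. Friedl and Vidussi \cite{FV07} introduced the invariants
\[
\Delta_L^k=\prod_{[\alpha]\in\mathcal R_k(L)}\Delta_L^\alpha\in\Z[t_1^{\pm1},\dots,t_m^{\pm1}],\qquad k\geq1,
\]
where $\mathcal R_k(L)$ is the set of conjugacy classes of such homomorphisms. All equalities between these polynomials are meant up to units.

The main theorem of \cite{FV07}, which extends a result of Silver and Williams \cite{SW06}, says that the $\Delta_L^k$ are all trivial only for the unknot and the Hopf link. The same paper shows that the sequence detects the trefoil and the figure--8 knot, and asks how well it distinguishes knots in general. Later work shows that it detects fiberedness \cite{FV11,FV13}. Our first theorem answers the question for every knot, up to finite ambiguity.

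\begin{theorem}\label{thm:detect}
For a knot $K$, let $\mathcal D(K)$ be the set of knots $K'$ such that $\Delta_{K'}^k=\Delta_K^k$ for all $k$.
\begin{enumerate}
\item If $K$ is fibered, then $\mathcal D(K)$ is finite.
\item If $K$ is not fibered, then $\mathcal D(K)$ contains infinitely many hyperbolic knots.
\end{enumerate}
\end{theorem}

By work of Liu \cite{Li23} and Xu \cite{Xu26}, finite volume hyperbolic 3--manifolds are distinguished from one another by the finite quotients of their groups. This does not give (1), because the product $\Delta_K^k$ does not record which factor comes from which quotient. Indeed, (2) shows that the sequence can carry far less information than the set of finite quotients.

Part (1) comes from measuring how far the $\Delta_L^k$ are from being trivial. Let $\rho(L)\in[1,\infty]$ be the supremum of $1$ and of the moduli of the zeros in $\C^*$ of all the polynomials $\Delta_L^k(t,\dots,t)$. The \emph{dilatation} $\lambda(f)$ of a surface homeomorphism $f$ is the largest number $\lambda_0^{1/k}$, where $\lambda_0$ is the stretch factor of a pseudo-Anosov piece of a power $f^k$. It is $1$ if there is no such piece. For a fibered link, $\lambda(L)$ is the dilatation of the monodromy.

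\begin{theorem}\label{thm:roots}
Every fibered link $L$ satisfies $\sqrt{\lambda(L)}\leq\rho(L)\leq\lambda(L)$.
\end{theorem}

For all other links $\rho(L)=\infty$, by \cite{FV13}. Theorem \ref{thm:roots} is a case of a statement about surfaces. Our surfaces are compact, connected and oriented, and their homeomorphisms preserve orientation. Let $\spr(h)$ be the spectral radius of a homeomorphism $h$ on $H_*(\,\cdot\,;\C)$. Let $\rho(f)$ be the supremum of $\spr(h)$ over all lifts $h$ of $f$ to finite connected covers.

\begin{theorem}\label{thm:surface}
Every surface homeomorphism $f$ satisfies $\sqrt{\lambda(f)}\leq\rho(f)\leq\lambda(f)$.
\end{theorem}

The upper bound is classical. McMullen \cite{Mc13} showed that it is strict for pseudo-Anosov maps with an interior singularity of odd order, and conjectured that $\rho(f)>1$ whenever $\lambda(f)>1$. The conjecture was proved by Liu \cite{Li20}, and independently by Hadari \cite{Ha20} for surfaces with boundary. To our knowledge no lower bound tending to infinity with $\lambda(f)$ was known, and such a bound is what Theorem \ref{thm:detect} needs. It also follows that a given surface has only finitely many conjugacy classes of pseudo-Anosov maps with $\rho$ below a given constant. Together with \cite{KMc18}, it gives $\operatorname{Vol}(K)\leq6\pi(2g-1)\log\rho(K)$ for a hyperbolic fibered knot of genus $g$.

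From Hadari and Liu we take the idea of looking at the periodic orbits that lie in a face of Fried's cone of homology directions \cite{Fr82} of a finite cover. The new point is that we prescribe the face. We arrange that it consists of a horseshoe with almost half of the entropy, in which all fixed points have the same index. The proof does not use the theorems of \cite{Ha20,Li20}.

Finally, the finite ambiguity in Theorem \ref{thm:detect} cannot be removed, or even bounded.

\begin{proposition}\label{prop:examples}
For every $n$ there are $n$ prime fibered knots which have pairwise non-isomorphic groups and the same sequence $(\Delta^k)_{k\geq1}$.
\end{proposition}

Section \ref{sec:covers} relates the polynomials to lifts of the monodromy. Section \ref{sec:surface} contains the proofs of Theorems \ref{thm:roots} and \ref{thm:surface}, and Section \ref{sec:detect} that of Theorem \ref{thm:detect}. Section \ref{sec:examples} proves Proposition \ref{prop:examples} and states two questions that we could not settle.

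\section{Twisted Alexander polynomials and lifts of the monodromy}\label{sec:covers}

\subsection{Spectral radii and subsurfaces}
The two lemmas here are routine. The general case is also reduced to the closed one in \cite{Li20}.

\begin{lemma}\label{lem:sub}
Let $f$ be a homeomorphism of $\Sigma$, and let $\Sigma_0\subset\Sigma$ be a $\pi_1$--injective subsurface, possibly $\Sigma$ itself, with $f^k(\Sigma_0)=\Sigma_0$ for some $k\geq1$. If $h$ is a lift of $f^k|_{\Sigma_0}$ to a finite cover $\Sigma_0'$, then $\spr(h)\leq\rho(f)^k$.
\end{lemma}

\begin{proof}
Finitely generated subgroups of $\pi_1\Sigma$ are separable \cite{Sc78}. Hence there is a finite characteristic cover $\hat\Sigma\to\Sigma$ in which some component $\hat\Sigma_0$ of the preimage of $\Sigma_0$ covers $\Sigma_0'$. Let $\hat f$ be a lift of $f$ to $\hat\Sigma$. There are finitely many such components, and finitely many covering maps $\hat\Sigma_0\to\Sigma_0'$ over $\Sigma_0$. So for some $j\geq1$ the map $\hat f^{kj}$ preserves $\hat\Sigma_0$ and covers $h^j$.

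With complex coefficients, $H_1(\hat\Sigma_0)$ surjects onto $H_1(\Sigma_0')$. The kernel of $H_1(\hat\Sigma_0)\to H_1(\hat\Sigma)$ lies in the span of the boundary curves, where all eigenvalues are roots of unity. Thus $\spr(h)^j\leq\spr(\hat f)^{kj}$.
\end{proof}

\begin{lemma}\label{lem:closed}
If $\rho(f)\geq\sqrt{\lambda(f)}$ holds for pseudo-Anosov maps of closed surfaces of genus at least two, then it holds for all surface homeomorphisms.
\end{lemma}

\begin{proof}
We may assume $\lambda(f)>1$. After an isotopy, some power $f^k$ has a pseudo-Anosov piece $\Sigma_0$ with stretch factor $\lambda(f)^k$. Choose a finite characteristic cover of $\Sigma_0$ whose boundary components all cover their images with degree at least three. Lift $f^k|_{\Sigma_0}$ to it, and collapse each boundary component to a point. The new singularities have at least three prongs, so we get a pseudo-Anosov map $\bar f$ of a closed surface of genus at least two, with $\lambda(\bar f)=\lambda(f)^k$.

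Each lift of $\bar f$ to a finite cover is obtained by collapsing the boundary from a lift of $f^k|_{\Sigma_0}$, and collapsing is surjective on $H_1$. Lemma \ref{lem:sub} gives $\rho(\bar f)\leq\rho(f)^k$.
\end{proof}

\subsection{Permutation representations and finite covers}
Let $\phi:\pi_1X(L)\to\Z$ send every meridian to $1$. The link is fibered exactly when $\phi$ is induced by a fibration over $S^1$. Let $\Delta_{L,\phi}^\alpha$ be the order of $H_1(X(L);\Z^k[t^{\pm1}])$, where $g$ acts by $t^{\phi(g)}\alpha(g)$.

Both $\Delta_L^\alpha$ and $\Delta_{L,\phi}^\alpha$ are products over the orbits of $\alpha$. Adding a fixed point to $\alpha$ shows that $\Delta_L^k$ divides $\Delta_L^{k+1}$. Suppose that $\alpha$ is transitive with point stabilizer $\Gamma$, and let $\phi(\Gamma)=d\Z$ with $d>0$. By Shapiro's lemma, both polynomials are untwisted Alexander polynomials of the cover with group $\Gamma$. The specialization formula for these (see \cite[Section 2]{FV07} and \cite{Tu01}) gives
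\begin{equation}\label{eq:special}
\Delta_{L,\phi}^\alpha=\begin{cases}\Delta_L^\alpha&\text{if }m=1,\\ (t^d-1)\,\Delta_L^\alpha(t,\dots,t)&\text{if }m>1.\end{cases}
\end{equation}

\begin{theorem}[\cite{FV13}]\label{thm:vanish}
If $L$ is not fibered, then $\Delta_{L,\phi}^\alpha=0$ for the regular representation $\alpha$ of some finite quotient of $\pi_1X(L)$. Consequently $\Delta_L^k(t,\dots,t)=0$ for all large $k$.
\end{theorem}

\begin{lemma}\label{lem:rho}
If $L$ is fibered with monodromy $f$, then $\rho(L)=\rho(f)$.
\end{lemma}

\begin{proof}
For $\alpha$, $\Gamma$ and $d$ as above, the cover with group $\Gamma$ is the mapping torus of a lift $h$ of $f^d$. So $\Delta_{L,\phi}^\alpha=\det(t^d-h_*)$, where $h_*$ acts on first homology. By Lemma \ref{lem:sub}, the zeros have modulus at most $\rho(f)$. Conversely, the mapping torus of any lift of $f$ is such a cover, with $d=1$. Now apply \eqref{eq:special}.
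\end{proof}

\section{Proof of Theorems \ref{thm:roots} and \ref{thm:surface}}\label{sec:surface}

By Lemmas \ref{lem:closed} and \ref{lem:rho}, it is enough to prove $\rho(f)\geq\sqrt\lambda$ when $f$ is a pseudo-Anosov map of a closed surface $\Sigma$ of genus at least two, with $\lambda=\lambda(f)$.

Let $\pi$ be the group of all lifts of powers of $f$ to the universal cover $\tilde\Sigma$. Put $\phi(g)=k$ if $g$ is a lift of $f^k$, and let $F=\ker\phi=\pi_1\Sigma$. Then $\pi$ is the fundamental group of the mapping torus, which is a closed hyperbolic 3--manifold \cite{Th86}. In particular $\pi$ is word hyperbolic, and nontrivial elements have infinite cyclic centralizers. We use two deep results about $\pi$.

\begin{theorem}[Kahn--Markovic \cite{KM12}, Bergeron--Wise \cite{BW12}]\label{thm:KM}
Any two distinct points of $\partial\mathbb H^3$ are separated by the limit set of a quasi-Fuchsian closed surface subgroup of $\pi$.
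\end{theorem}

\begin{theorem}[Agol \cite{Ag13}, building on work of Wise]\label{thm:lerf}
Every finitely generated subgroup of $\pi$ is an intersection of subgroups of finite index.
\end{theorem}

\subsection{A horseshoe}
Give $\tilde\Sigma$ the singular flat metric of $f$, which is CAT(0). An element $g$ with $\phi(g)=k\neq0$ has at most one fixed point. Indeed, $g$ would preserve the geodesic between two fixed points, while multiplying its two transverse measures by $\lambda^k$ and $\lambda^{-k}$.

\begin{lemma}\label{lem:horseshoe}
There are a rectangle $Q\subset\tilde\Sigma$, whose interior embeds in $\Sigma$, and a subsemigroup $P\subset\pi$ such that:
\begin{enumerate}
\item every $g\in P$ has $\phi(g)>0$ and has a fixed point of index $-1$ in the interior of $Q$;
\item the sets $P_l=\{g\in P:\phi(g)=l\}$ satisfy $\limsup_{l\to\infty}|P_l|^{1/l}\geq\lambda$.
\end{enumerate}
\end{lemma}

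\begin{proof}
The map $f$ has a Markov partition whose transition matrix is primitive with spectral radius $\lambda$ \cite{FLP}. Let $Q=[0,a]\times[0,b]$ be a lift of one of its rectangles. Let $P^\pm$ be the set of $g$ with $l=\phi(g)>0$ that map a strip $I\times[0,b]$ onto a strip $[0,a]\times J$ by an affine map with linear part $\pm\operatorname{diag}(\lambda^l,\lambda^{-l})$, for some closed intervals $I\subset(0,a)$ and $J\subset(0,b)$. These sets multiply according to their signs. Each element has a fixed point in the interior of $I\times J$, and for $g\in P^+$ its index is the sign of $(1-\lambda^l)(1-\lambda^{-l})$. So $P=P^+$ satisfies (1).

For some $c>0$ and all large $l$, the Markov property gives at least $c\lambda^l$ vertical strips of $Q$ that lifts of $f^l$ map onto horizontal strips of $Q$. At most two of them touch the vertical sides, and at most two have images touching the horizontal sides. The others give elements of $P^+\cup P^-$, which are distinct because their fixed points are distinct. If $P^-$ is nonempty, multiplication by one of its elements embeds $P^-$ in $P^+$. This proves (2).
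\end{proof}

Choose a compact set $Z\supset Q$ whose $F$--translates cover $\tilde\Sigma$. The set $T=\{g:\phi(g)=1,\ gZ\cap Z\neq\emptyset\}$ is finite. We give $\pi$ the left-invariant word metric $d$ defined by $T$ together with a finite generating set of $F$, and write $|g|=d(1,g)$. Then
\[
\eps(g):=|g|-\phi(g)\geq0,\qquad \eps(gh)\leq\eps(g)+\eps(h).
\]
Call $g$ \emph{ascending} if $\eps(g)=0$. A product of ascending elements is ascending, and its length is the sum of their lengths.

\begin{lemma}\label{lem:ascending}
All elements of $P$ are ascending. Every $g$ with $\phi(g)>0$ that has a fixed point in $\tilde\Sigma$ is conjugate to an ascending element.
\end{lemma}

\begin{proof}
It suffices to show that $g$ is ascending if $k=\phi(g)>0$ and $g$ fixes a point $y\in Z$. Choose $g_0=1,g_1,\dots,g_k=g$ with $\phi(g_i)=i$ and $g_iy\in Z$. Then $g_ig_{i-1}^{-1}\in T$, so $|g|\leq k$.
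\end{proof}

\subsection{Isolating a horseshoe in a finite cover}
The following proposition is the heart of the paper.

\begin{proposition}\label{prop:isolate}
Let $z\neq1$ be ascending. There is an integer $N\geq1$ with the following property. Let $E$ be any finite nonempty set of ascending elements on which $\phi$ is constant, and put $a_x=xz^{2N}x$ for $x\in E$. Then the $a_x$ freely generate a free group. Moreover, there are a finite index subgroup $\Gamma\subset\pi$ containing all $a_x$ and a homomorphism $\theta:\Gamma\to\Z$ such that:
\begin{enumerate}
\item $\theta(a_x)=0$ for all $x\in E$;
\item if $g\in\ker\theta$ is conjugate in $\pi$ to a nontrivial ascending element, then $g$ is conjugate to a positive word in the $a_x$.
\end{enumerate}
\end{proposition}

It is essential that $N$ does not depend on $E$. We will place a quasi-Fuchsian surface across the middle of each $a_x$, and $\theta$ will be a combination of $\phi$ and the intersection number with these surfaces. Steps 1--3 are a ping-pong argument of a familiar kind (compare \cite{Gi99}, and \cite{Go22} for chains).

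Write $(g,h)_u=\frac12\bigl(d(u,g)+d(u,h)-d(g,h)\bigr)$, and fix $\delta\geq0$ such that
\begin{equation}\label{eq:hyp}
(g,g'')_u\geq\min\{(g,g')_u,(g',g'')_u\}-\delta\qquad\text{for all }g,g',g'',u\in\pi.
\end{equation}

\subsubsection*{Step 1: a wall}
For $s>0$ let
\[
V^\pm(s)=\{g\in\pi:(g,z^{\pm j})_1\geq s\text{ for some }j\geq1\}.
\]
As $s\to\infty$ these sets shrink to the endpoints $z^{\pm\infty}\in\partial\pi=\partial\mathbb H^3$. Their elements have length at least $s$. Since $d(g,z^{-j})\geq\phi(g)+|z^j|$, we also have
\begin{equation}\label{eq:down}
\eps(g)\geq2s\qquad\text{for }g\in V^-(s).
\end{equation}

By Theorem \ref{thm:KM} there is a quasi-Fuchsian subgroup $W$ whose limit set separates $z^{+\infty}$ from $z^{-\infty}$. We may assume that $W$ preserves both sides. It acts cocompactly on the convex hull of its limit set. Let $O$ be the component of the complement of this hull in $\mathbb H^3$ on the side of $z^{+\infty}$. Fix $o\in\mathbb H^3$, and put $\beta(g)=1$ if $go\in O$ and $\beta(g)=0$ otherwise. Then, for suitable constants $r_0$ and $C\geq1$:
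\begin{enumerate}
\item[(W1)] $\beta(wg)=\beta(g)$ for $w\in W$, and adjacent vertices of the Cayley graph with different values of $\beta$ both lie within $r_0$ of $W$;
\item[(W2)] $\beta=1$ on $V^+(C)$ and $\beta=0$ on $V^-(C)$;
\item[(W3)] $(g,h)_1\leq C$ if $g$ and $h$ lie in two different sets among $V^+(C)$, $V^-(C)$, $W$.
\end{enumerate}
Here (W3) holds because, for large $s$, the sets $V^+(s)$, $V^-(s)$ and $W$ have disjoint closures in $\pi\cup\partial\pi$. Put $C'=C+2\delta$ and $D=8C'$. Passing to a finite index subgroup of $W$ and enlarging $r_0$, we may also assume that all nontrivial elements of $W$ have length at least $D$.

A \emph{chain} is a sequence $g_0,\dots,g_k$ in $\pi$ with $d(g_{i-1},g_i)\geq D$ and $(g_{i-1},g_{i+1})_{g_i}\leq C$ for all $i$. Its \emph{steps} are the elements $g_{i-1}^{-1}g_i$. Every chain satisfies
\begin{equation}\label{eq:chain}
(g_h,g_j)_{g_i}\leq C'\qquad\text{for }h<i<j.
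\end{equation}
To see this, we show by induction on $i>h$ that $(g_h,g_{i+1})_{g_i}\leq C+\delta$. If this holds for $i-1$, then $(g_h,g_{i-1})_{g_i}\geq D-C-\delta>C+3\delta$, and \eqref{eq:hyp} gives it for $i$. By symmetry $(g_{i+1},g_j)_{g_i}>C+3\delta$, and one more use of \eqref{eq:hyp} gives \eqref{eq:chain}. In particular, the endpoints of a chain with $k\geq1$ are distinct.

\subsubsection*{Step 2: the choice of $N$}
Choose $N\geq D+\delta$ larger than the number of elements in the ball of radius $2D+6\delta$. Now let $E$ be given. For an \emph{index} $\xi=(x,e)\in E\times\{\pm1\}$, put $\sgn\xi=e$ and $p_\xi=x^ez^{eN}$. With $n=\phi(a_x)$ we have
\[
a_x=p_{(x,1)}p_{(x,-1)}^{-1},\qquad\phi(p_\xi)=\tfrac n2\sgn\xi.
\]

\begin{lemma}\label{lem:ports}
For indices $\xi\neq\eta$, both $p_\xi^{-1}$ and $p_\xi^{-1}p_\eta$ lie in $V^{-\sgn\xi}(D)$.
\end{lemma}

\begin{proof}
Replacing $\phi$ by $-\phi$, and $z$ and the elements of $E$ by their inverses, we may assume $\xi=(x,-1)$. Then $p_\xi^{-1}=z^Nx$, and $p_\xi^{-1}p_{(y,1)}=z^Nxyz^N$. Each of these is joined to $1$ by a geodesic through $z^N$, so it lies in $V^+(D)$.

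It remains to treat $s=z^Nxy^{-1}z^{-N}$ with $x\neq y$. Let $u=z^Nx=sz^Ny$. Since $d(1,u)=d(s,u)$, we have $(s,u)_1=|s|/2$. Also $(u,z^N)_1=N|z|$. So \eqref{eq:hyp} gives $s\in V^+(D)$, provided that $|s|\geq2D+2\delta$.

Suppose instead that $|s|<2D+2\delta$, and let $0\leq j\leq N$. The points $z^j$ and $sz^j$ lie on geodesics from $1$ and from $s$ to $u$, both at distance $|u|-j|z|$ from $u$. Applying \eqref{eq:hyp} to $z^j,1,s,sz^j$ gives
\[
(z^j,sz^j)_u\geq\min\{|u|-j|z|,\ |u|-|s|/2\}-2\delta.
\]
Hence $|z^{-j}sz^j|\leq|s|+4\delta<2D+6\delta$. By the choice of $N$, two of the elements $z^{-j}sz^j$ coincide, so $s$ commutes with a positive power of $z$. The centralizer of this power is infinite cyclic, and $\phi$ is injective on it. As $\phi(s)=0$, we get $s=1$ and $x=y$, a contradiction.
\end{proof}

\subsubsection*{Step 3: reduced words}
A \emph{letter} is a triple $(\xi,w,\eta)$, where $\xi,\eta$ are indices with the same first coordinate, $w\in W$, and either $w\neq1$ or $\xi\neq\eta$. It represents the element $p_\xi wp_\eta^{-1}$. The letters with $w=1$ are the $a_x^{\pm1}$. Let $B$ be the subgroup generated by all letters. It is finitely generated, because $W$ is.

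A word $(\xi_1,w_1,\eta_1)\cdots(\xi_k,w_k,\eta_k)$ is \emph{reduced} if $\eta_i\neq\xi_{i+1}$ for all $i$. When $\eta_i=\xi_{i+1}$ the two letters merge or cancel, so every element of $B$ is represented by a reduced word.

\begin{lemma}\label{lem:words}
Let $b\in B$ be represented by a reduced word as above, and let $u_i$ be the product of its first $i-1$ letters and $p_{\xi_i}$.
\begin{enumerate}
\item If $k\geq1$, then $1,u_1,u_1w_1,\dots,u_k,u_kw_k,b$ is a chain, where $u_iw_i$ is omitted when $w_i=1$.
\item If $\zeta$ is an index, and $k=0$ or $\zeta\neq\xi_1$, then $\beta(p_\zeta^{-1}b)=(1-\sgn\zeta)/2$.
\end{enumerate}
\end{lemma}

\begin{proof}
By Lemma \ref{lem:ports}, the term before $u_i$ lies in $u_iV^{-\sgn\xi_i}(D)$, and the term after $u_iw_i$ lies in $u_iw_iV^{-\sgn\eta_i}(D)$. If $w_i=1$, the two signs are opposite. So (1) follows from (W3).

For $k=0$, part (2) follows from Lemma \ref{lem:ports} and (W2). For $k\geq1$, the sequence in (1) remains a chain, for the same reason, if its first term is replaced by $p_\zeta$. The first step then lies in $V^{-\sgn\zeta}(D)$, and \eqref{eq:chain} gives $(u_1,b)_{p_\zeta}\geq D-C'$. By \eqref{eq:hyp}, $p_\zeta^{-1}b\in V^{-\sgn\zeta}(C)$, and (W2) applies.
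\end{proof}

A freely reduced word in the $a_x^{\pm1}$ is reduced in our sense. So (1) shows that the $a_x$ freely generate a free group.

\subsubsection*{Step 4: counting walls}
The set $Bp_{(x,1)}=Bp_{(x,-1)}$ is a union of cosets $uW$. For $g,h\in\pi$ define
\begin{gather*}
\psi_B(g,h)=\sum_{x\in E}\ \sum_{uW\subset Bp_{(x,1)}}\bigl(\beta(u^{-1}h)-\beta(u^{-1}g)\bigr),\\
\theta_B(g,h)=\phi(h)-\phi(g)-n\psi_B(g,h).
\end{gather*}
By (W1), only finitely many terms are nonzero. Both functions are $B$--invariant and additive along paths, so $\theta_B(1,\cdot)$ is a homomorphism on $B$. With $r=r_0+\max|p_\xi|$, we have
\begin{equation}\label{eq:support}
d(g,h)=1\text{ and }\psi_B(g,h)\neq0\quad\Longrightarrow\quad d(g,B)\leq r\text{ and }d(h,B)\leq r.
\end{equation}

\begin{lemma}\label{lem:key}
If $\ell=(\xi,w,\eta)$ is a letter, then $\theta_B(1,\ell)=\phi(w)$. If $b$ is represented by a reduced word in which exactly $\nu$ letters are not of the form $a_x$, then
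\[
\theta_B(1,b)+2\eps(b)\geq\nu.
\]
\end{lemma}

\begin{proof}
Let $x$ be the first coordinate of $\xi$. The term of $\psi_B(1,\ell)$ given by $x$ and $p_\xi W$ is
\[
\beta(wp_\eta^{-1})-\beta(p_\xi^{-1})=(\sgn\xi-\sgn\eta)/2.
\]
Consider any other term, given by $y$ and $uW$. Write $uW=c^{-1}p_\zeta W$, where $\zeta=(y,\pm1)$ and $c\in B$ has as short a reduced word as possible. This word does not start with the index $\zeta$, since its first letter could then be dropped. If it is nonempty, then reducing $c\ell$ gives the empty word or a word with the same first index. If it is empty, then $\zeta\neq\xi$. In both cases Lemma \ref{lem:words}(2) gives $\beta(p_\zeta^{-1}c\ell)=\beta(p_\zeta^{-1}c)$, so the term vanishes. Since $\phi(\ell)=\phi(w)+n(\sgn\xi-\sgn\eta)/2$, the first claim follows.

For the second claim we may assume that the word is nonempty, and use the chain of $b$. Call a step \emph{bad} if it is one of the $w_i\neq1$ with $\phi(w_i)\leq0$, or if it is the step leaving $u_i$ and the $i$-th letter is some $a_x^{-1}$. Steps of the second kind lie in $V^-(D)$. By \eqref{eq:down}, every bad step $s$ has $\eps(s)\geq D=8C'$.

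Cut the chain at the endpoints of the bad steps. By \eqref{eq:chain}, each cut increases the total distance between endpoints by at most $2C'$. Since $\eps\geq0$ on the remaining pieces,
\[
\eps(b)\geq\sum_{s\text{ bad}}(\eps(s)-4C')\geq\frac12\sum_{s\text{ bad}}\eps(s).
\]
Hence $\theta_B(1,b)+2\eps(b)\geq\sum_i\phi(w_i)+\sum_{s\text{ bad}}\eps(s)$. On the right, a letter with $w_i\neq1$ contributes either $\phi(w_i)\geq1$ or $\phi(w_i)+\eps(w_i)=|w_i|\geq1$. A letter $a_x^{-1}$ contributes at least $D$.
\end{proof}

Put $C_1=8r+2\max_{|g|\leq r}|\theta_B(1,g)|$. We claim that
\begin{equation}\label{eq:run}
\theta_B(g,h)\geq-C_1\quad\text{if $g,h$ lie within $r$ of $B$ and $g^{-1}h$ is ascending.}
\end{equation}
Indeed, take $b,b'\in B$ within $r$ of $g,h$. Then $\eps(b^{-1}b')\leq4r$, so $\theta_B(b,b')\geq-8r$ by Lemma \ref{lem:key}. The terms $\theta_B(g,b)$ and $\theta_B(b',h)$ account for the rest of $C_1$.

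\subsubsection*{Step 5: the finite cover}
Fix a finite generating set of $B$. Choose $R>2r+C_1$ such that $R\geq r+|b|$ for each generator $b$. By Theorem \ref{thm:lerf} there is a finite index subgroup $\Gamma\supset B$ whose elements of length at most $R$ all lie in $B$. Distinct cosets $\gamma B\subset\Gamma$ are then more than $R$ apart. Define
\[
\psi(g,h)=\sum_{\gamma B\subset\Gamma}\psi_B(\gamma^{-1}g,\gamma^{-1}h),\qquad\theta(g,h)=\phi(h)-\phi(g)-n\psi(g,h).
\]
By \eqref{eq:support}, each edge contributes to at most one term. These functions are $\Gamma$--invariant and additive, so $\theta(\gamma):=\theta(1,\gamma)$ is a homomorphism $\Gamma\to\Z$. A geodesic from $1$ to a generator of $B$ stays more than $r$ away from the other cosets. Hence $\theta=\theta_B(1,\cdot)$ on $B$, and Lemma \ref{lem:key} gives part (1) of Proposition \ref{prop:isolate}.

For part (2), let $g\in\ker\theta$ be conjugate to a nontrivial ascending element, and put $k=\phi(g)>0$. There is an edge path $(c_i)_{i\in\Z}$ with $\phi(c_{i+1})=\phi(c_i)+1$ and $gc_i=c_{i+k}$. For every $i$ we have $\theta(c_i,c_{i+k})=\theta(g)=0$. Say that $c_i$ \emph{visits} a coset $\gamma B\subset\Gamma$ if it lies within $r$ of it. Each vertex visits at most one coset. If no coset is visited, then $\theta(g)=k>0$, which is impossible.

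Suppose that at least two cosets are visited. Group consecutive visits to the same coset into maximal runs. By periodicity the runs are finite, and the shift by $k$ permutes them. From the first to the last vertex of a run no other coset is visited, so $\theta\geq-C_1$ there by \eqref{eq:run}. From the end of one run to the start of the next, $\psi$ vanishes and the path has length greater than $R-2r$, so $\theta>C_1$ there. Summing over a period gives $\theta(g)>0$, which is again impossible.

So exactly one coset is visited, and $g$ preserves it. After conjugating in $\Gamma$ we have $g\in B$. Conjugate further in $B$ so that $g$ has as short a reduced word as possible. If the last index of this word equals the first, then by minimality the word is a single letter $(\xi,w,\xi)$. This gives $\theta(g)=\phi(w)=k>0$, a contradiction. Hence all powers of the word are reduced. If it has $\nu$ letters not of the form $a_x$, Lemma \ref{lem:key} gives $j\nu\leq2\eps(g^j)$ for all $j\geq1$. But $\eps(g^j)$ is bounded, because $g$ is conjugate to an ascending element. Thus $\nu=0$, and Proposition \ref{prop:isolate} is proved. \qed

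\subsection{End of the proof}
Fix $z\in P$, and let $N$ be given by Proposition \ref{prop:isolate}. Apply the proposition to $E=P_l$, for any $l$ with $P_l\neq\emptyset$. By Lemma \ref{lem:ascending} this is a finite set of ascending elements. All positive words in the $a_x$ lie in $P$, and $n=2l+2N\phi(z)$.

Fix $j\geq1$. For $q\geq1$ let $\Gamma_q=\theta^{-1}(q\Z)$ and $\Sigma_q=(F\cap\Gamma_q)\backslash\tilde\Sigma$. The elements $g\in\Gamma_q$ with $\phi(g)=nj$ form a coset of $F\cap\Gamma_q$, which contains $a_x^j$. They induce a lift $h_q$ of $f^{nj}$ to $\Sigma_q$, and the fixed points of $h_q$ are the images of their fixed points.

Let $y$ be a fixed point of $h_1$. Each point of $\tilde\Sigma$ over $y$ is fixed by a unique $g\in\Gamma$ with $\phi(g)=nj$. These elements are conjugate in $\Gamma$, so they have a common value $\theta(y)$. Let $Y$ be the set of fixed points with $\theta(y)=0$. By Lemma \ref{lem:ascending}, Proposition \ref{prop:isolate}(2) and Lemma \ref{lem:horseshoe}(1), every point of $Y$ has index $-1$.

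The $|E|^j$ positive words of length $j$ are distinct elements with the same value of $\phi$. Since $F$ acts freely, they have distinct fixed points. These lie in the interior of $Q$, which embeds in $\Sigma_1$. Therefore $|Y|\geq|E|^j$.

Take $q$ larger than all the numbers $|\theta(y)|$, and let $e$ be the degree of $\Sigma_q\to\Sigma_1$. The fixed points of $h_q$ are then exactly the $e|Y|$ points over $Y$. The Lefschetz formula and Lemma \ref{lem:sub} give
\[
e|E|^j\leq\bigl(2+b_1(\Sigma_q)\bigr)\spr(h_q)\leq e\bigl(2+b_1(\Sigma_1)\bigr)\rho(f)^{nj}.
\]
The surface $\Sigma_1$ does not depend on $j$. Cancelling $e$ and letting $j\to\infty$, we obtain
\[
\rho(f)\geq|P_l|^{1/(2l+2N\phi(z))}.
\]
Since $N$ does not depend on $l$, Lemma \ref{lem:horseshoe}(2) yields $\rho(f)\geq\sqrt\lambda$. This proves Theorems \ref{thm:surface} and \ref{thm:roots}. \qed

\section{Proof of Theorem \ref{thm:detect}}\label{sec:detect}

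\subsection{Fibered knots}
On a given surface there are only finitely many conjugacy classes of pseudo-Anosov maps with dilatation below a given constant. This is due to Arnoux--Yoccoz and Ivanov; see \cite[Theorem 14.9]{FM12}. We need a version for all fibered knots. Baldwin, Hanselman and Sivek \cite{BHS26} prove a similar statement, with the dilatation replaced by the growth of knot Floer homology in branched covers.

\begin{lemma}\label{lem:finite}
For any $g$ and $M$, there are only finitely many fibered knots $K$ of genus at most $g$ with $\lambda(K)\leq M$.
\end{lemma}

\begin{proof}
We use induction on $g$, the case $g=0$ being clear. Let $K$ be nontrivial, and let $Y$ be the JSJ piece of $X(K)$ containing the boundary. The rest of $X(K)$ consists of the exteriors of nontrivial knots $J_1,\dots,J_r$, where $r\geq0$. The JSJ tori are the suspensions of the canonical reducing curves of the monodromy. So the fiber meets $Y$ in a connected surface $\Sigma_0$ with $\chi(\Sigma_0)<0$, and it meets $X(J_i)$ in $w_i\geq1$ copies of a fiber of $J_i$. Thus
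\[
2g(K)-1=-\chi(\Sigma_0)+\sum_iw_i\bigl(2g(J_i)-1\bigr),\qquad\lambda(J_i)\leq M^{w_i}.
\]
This bounds $r$, the $w_i$ and $|\chi(\Sigma_0)|$, and shows that $g(J_i)<g$. By induction there are finitely many possibilities for the $J_i$.

If $Y$ is Seifert fibered, then $K$ is a torus knot, a cable of $J_1$, or the connected sum of the $J_i$. The genus bounds the torus and cabling parameters, so finitely many knots arise.

Otherwise $Y$ is hyperbolic, and the monodromy on $\Sigma_0$ is pseudo-Anosov with dilatation at most $M$. So there are finitely many pairs $(Y,\Sigma_0)$. By the splice description of knots \cite{Bu06}, filling $Y$ along the meridian of $K$ gives the exterior of an $r$--component unlink ($S^3$ if $r=0$). The longitudes of this unlink are glued to the meridians of the $J_i$. The filled manifold is not hyperbolic, so Thurston's Dehn surgery theorem \cite{Th79} leaves finitely many choices for the meridian of $K$. Each choice determines the meridian slope of $J_i$, as the slope on its torus that is null-homologous after filling. The longitude of $J_i$ is the slope of $\partial\Sigma_0$. Hence there are finitely many gluings, and finitely many possibilities for $X(K)$ together with its meridian.
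\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:detect}(1)]
Let $K$ be fibered and $K'\in\mathcal D(K)$. Then $\rho(K')=\rho(K)<\infty$, so $K'$ is fibered by Theorem \ref{thm:vanish}. The two knots have the same Alexander polynomial $\Delta^1$, hence the same genus. By Theorem \ref{thm:roots}, $\lambda(K')\leq\rho(K)^2$. Now apply Lemma \ref{lem:finite}.
\end{proof}

\subsection{Non-fibered knots}
Here the topological input is Kawauchi's theory of almost identical imitations. The following statement combines \cite[Theorem 1.1]{Ka89b} with the basic properties of imitation maps from \cite{Ka89a}.

\begin{theorem}[Kawauchi]\label{thm:kawauchi}
For every link $L\subset S^3$ there are a hyperbolic link $L^*$ and a map $q:S^3\to S^3$ such that:
\begin{enumerate}
\item $q$ maps a tubular neighborhood of $L^*$ homeomorphically onto one of $L$, and maps $X(L^*)$ to $X(L)$;
\item the map $X(L^*)\to X(L)$ is surjective on $\pi_1$, and induces isomorphisms on homology over every covering space of $X(L)$;
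\item deleting corresponding components of $L^*$ and $L$ gives equivalent links.
\end{enumerate}
\end{theorem}

\begin{lemma}\label{lem:initial}
For every link $L$ and every $k_0$, there are hyperbolic links $L'$, with infinitely many different exteriors, such that $\Delta_{L'}^k=\Delta_L^k$ for all $k\leq k_0$.
\end{lemma}

\begin{proof}
Apply Theorem \ref{thm:kawauchi} to the split union of $L$ and an unknot $c$. We get a hyperbolic link $L^*\cup c^*$ in which $L^*$ is equivalent to $L$ and $c^*$ is unknotted. Surgery on $c^*$ with coefficient $1/n$ turns $L^*$ into a link $L_n\subset S^3$.

The same surgery on $c$ does not change $X(L)$. Since $q$ preserves meridians and longitudes, it extends to a map $q_n:X(L_n)\to X(L)$ that is a homeomorphism between the surgery solid tori. This map is surjective on $\pi_1$. By the Mayer--Vietoris sequence, it induces isomorphisms on homology with any coefficients pulled back from $X(L)$. So pulling back by $q_n$ injects $\mathcal R_k(L)$ into $\mathcal R_k(L_n)$ and preserves twisted Alexander polynomials.

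Suppose that $k\leq k_0$ and that $k_0!$ divides $n$. Let $\mu$ and $\ell$ be the meridian and longitude of $c^*$. A homomorphism $\pi_1X(L^*\cup c^*)\to S_k$ kills $\mu\ell^n$ if and only if it kills $\mu$. Hence $|\mathcal R_k(L_n)|=|\mathcal R_k(L^*)|=|\mathcal R_k(L)|$. The injection is therefore a bijection, and $\Delta_{L_n}^k=\Delta_L^k$.

For large $n$ the link $L_n$ is hyperbolic, and its volume tends to that of $L^*\cup c^*$ strictly from below \cite{Th79}. So infinitely many exteriors occur.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:detect}(2)]
By Theorem \ref{thm:vanish}, $\Delta_K^{k_0}=0$ for some $k_0$. The knots $K'$ of Lemma \ref{lem:initial} satisfy $\Delta_{K'}^k=\Delta_K^k$ for $k\leq k_0$. For $k>k_0$ both sides are multiples of $\Delta_K^{k_0}$, so both vanish.
\end{proof}

\begin{remark}
The same arguments give a version for an $m$--component link $L$. Consider the hyperbolic $m$--component links with the same sequence $\Delta^k(t,\dots,t)$ as $L$. They have finitely many exteriors if and only if $L$ is fibered. In the fibered case the degree of $\Delta^1(t,\dots,t)$ determines the fiber, and Theorem \ref{thm:roots} bounds the dilatation. In the other case Lemma \ref{lem:initial} applies.
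\end{remark}

\section{Examples and questions}\label{sec:examples}

Our examples exploit the fact that commuting permutations can be inverted simultaneously by a conjugation. Some care is needed because $\Delta^k$ is a product over conjugacy classes.

\begin{lemma}\label{lem:reverse}
Let $K$ be a fibered satellite knot with companion $J$. Let $K'$ be the satellite with the same pattern whose companion is the reverse $J^r$. Then $\Delta_K^k=\Delta_{K'}^k$ for all $k$.
\end{lemma}

\begin{proof}
Write $X(K)=X_0\cup_TX(J)$. Then $X(K')$ is obtained by regluing along the torus $T$ by $-\mathrm{id}$, and it is also fibered. Put $\Pi=\pi_1X(K)\times\Z$ and $\Pi'=\pi_1X(K')\times\Z$. For an action $\alpha$ of $\Pi$ on $\{1,\dots,k\}$, let $\Delta^\alpha$ be the polynomial of its restriction to $\pi_1X(K)$. Each class in $\mathcal R_k(K)$ arises from exactly $k!$ actions, by the orbit--stabilizer formula. So $\prod_\alpha\Delta^\alpha=(\Delta_K^k)^{k!}$. Decomposing actions into orbits, we see that it suffices to prove the following: for each $k$, the transitive actions of $\Pi$ and of $\Pi'$ give the same multiset of polynomials.

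We have $\Pi=\Pi_0*_A\Pi_J$, where $\Pi_0=\pi_1X_0\times\Z$, $\Pi_J=\pi_1X(J)\times\Z$ and $A=\pi_1T\times\Z$. Let $\Phi=\phi\times\mathrm{id}:\Pi\to\Z^2$, and note that $\Phi(A)=\Phi(\Pi_J)$. After inverting the factor $\Z$ of $\Pi_J$, the group $\Pi'$ is the amalgam that identifies $a\in A\subset\Pi_0$ with $a^{-1}\in\Pi_J$. The corresponding map $\Phi'$ equals $\Phi$ on $\Pi_0$ and $-\Phi$ on $\Pi_J$.

For transitive $\alpha$, let $\Lambda(\alpha)\subset\Z^2$ be the image of a point stabilizer, and let $\Delta_0^\alpha$ be the order of the twisted $H_0$ of the knot exterior. Then $\Delta_0^\alpha=(t^d-1)^e$, where $\Lambda(\alpha)$ meets $\Z\times0$ in $d\Z\times0$ and projects onto $e\Z$ in the second factor, with $d,e>0$. Put $\tau^\alpha=\Delta^\alpha/\Delta_0^\alpha$. It is enough to match the multisets of pairs $(\tau^\alpha,\Lambda(\alpha))$.

Fix a finite index subgroup $\Lambda\subset\Z^2$, and choose a base point in each $\Phi(A)$--orbit of $\Z^2/\Lambda$. Consider pairs $(\alpha,u)$, where $\alpha$ is transitive and $u:\{1,\dots,k\}\to\Z^2/\Lambda$ is equivariant. An action $\alpha$ admits $|\Z^2/\Lambda|$ such maps if $\Lambda(\alpha)\subset\Lambda$, and none otherwise. In each $A$--orbit, let $i$ be the least element that $u$ sends to a base point, and set $s(a\cdot i)=a^{-1}\cdot i$ for $a\in A$. Since $A$ is abelian, this defines an involution $s\in S_k$ with $s\alpha(a)s=\alpha(a)^{-1}$.

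Define an action $\alpha'$ of $\Pi'$ by $\alpha'=\alpha$ on $\Pi_0$ and $\alpha'=s\alpha s$ on $\Pi_J$. It is transitive, because $s$ preserves each $A$--orbit. The map $u$ is equivariant for $\Phi'$, because $s$ covers the reflection of each $\Phi(A)$--orbit in its base point. As $s$ depends only on $\alpha|_A$ and $u$, the assignment $(\alpha,u)\mapsto(\alpha',u)$ is a bijection.

By the Mayer--Vietoris sequence, $\tau^\alpha=\tau(X_0)\,\tau(X(J))/\tau(T)$, where each factor is the ratio of the orders of the twisted $H_1$ and $H_0$. Passing to $\alpha'$ leaves $\tau(X_0)$ and $\tau(T)$ unchanged, and replaces $t$ by $t^{-1}$ in $\tau(X(J))$. Characteristic polynomials of surface homeomorphisms are reciprocal up to units, so $\tau^{\alpha'}=\tau^\alpha$.

Thus, for every $\Lambda$, the transitive actions with $\Lambda(\alpha)\subset\Lambda$ give the same multiset of values $\tau^\alpha$ for both knots. Since $\Lambda(\alpha)$ has index at most $k$, downward induction on the index gives the same conclusion for the actions with $\Lambda(\alpha)=\Lambda$.
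\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:examples}]
Let $J=8_{17}$, which is prime, fibered and not invertible \cite{Ka79}. For $0\leq i\leq2n$, let $J_i$ be the connected sum of $i$ copies of $J$ and $2n-i$ copies of $J^r$. Let $K_i$ be the $(2,3)$--cable of $J_i$. The $K_i$ are prime and fibered, and by Lemma \ref{lem:reverse} they all have the same sequence.

If $K_i$ and $K_j$ have isomorphic groups, then a homeomorphism of $S^3$ takes one to the other \cite{Wh87,GL89}. By uniqueness of the JSJ decomposition it takes the companion to the companion. It preserves the orientation of $S^3$, since the mirror image of a $(2,3)$--cable is a $(2,-3)$--cable. So $J_j$ equals $J_i$ or $J_i^r=J_{2n-i}$. Uniqueness of the prime decomposition of oriented knots gives $j\in\{i,2n-i\}$. Hence $K_1,\dots,K_n$ have pairwise non-isomorphic groups.
\end{proof}

These examples are satellites. For hyperbolic fibered knots we obtain only finite ambiguity.

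\begin{question}
Does the sequence $\Delta_K^k$ determine a hyperbolic fibered knot up to mirror image and orientation?
\end{question}

The upper bound of Theorem \ref{thm:surface} is attained when the invariant foliations are orientable. By \cite{Mc13}, the exponent $1/2$ in the lower bound cannot be replaced by $1$. We do not know whether $1/2$ is optimal.

\begin{question}
What is the infimum of $\log\rho(f)/\log\lambda(f)$ over all pseudo-Anosov maps $f$?
\end{question}

\begin{thebibliography}{KMc18}

\bibitem[Ag13]{Ag13} I. Agol, \emph{The virtual Haken conjecture}, with an appendix by I. Agol, D. Groves and J. Manning, Doc. Math. 18 (2013), 1045--1087.

\bibitem[BHS26]{BHS26} J. A. Baldwin, J. Hanselman and S. Sivek, \emph{Ribbon concordance and fibered predecessors, II: the general case}, arXiv:2602.21109.

\bibitem[BW12]{BW12} N. Bergeron and D. T. Wise, \emph{A boundary criterion for cubulation}, Amer. J. Math. 134 (2012), 843--859. See Corollary 5.2 of arXiv:0908.3609.

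\bibitem[Bu06]{Bu06} R. Budney, \emph{JSJ-decompositions of knot and link complements in $S^3$}, Enseign. Math. 52 (2006), 319--359.

\bibitem[FM12]{FM12} B. Farb and D. Margalit, \emph{A primer on mapping class groups}, Princeton University Press, 2012.

\bibitem[FLP]{FLP} A. Fathi, F. Laudenbach and V. Po\'enaru, \emph{Travaux de Thurston sur les surfaces}, Ast\'erisque 66--67 (1979).

\bibitem[Fr82]{Fr82} D. Fried, \emph{The geometry of cross sections to flows}, Topology 21 (1982), 353--371.

\bibitem[FV07]{FV07} S. Friedl and S. Vidussi, \emph{Nontrivial Alexander polynomials of knots and links}, Bull. Lond. Math. Soc. 39 (2007), 614--622.

\bibitem[FV11]{FV11} S. Friedl and S. Vidussi, \emph{Twisted Alexander polynomials detect fibered 3--manifolds}, Ann. of Math. 173 (2011), 1587--1643.

\bibitem[FV13]{FV13} S. Friedl and S. Vidussi, \emph{A vanishing theorem for twisted Alexander polynomials with applications to symplectic 4--manifolds}, J. Eur. Math. Soc. 15 (2013), 2027--2041.

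\bibitem[Gi99]{Gi99} R. Gitik, \emph{Ping-pong on negatively curved groups}, J. Algebra 217 (1999), 65--72.

\bibitem[GL89]{GL89} C. McA. Gordon and J. Luecke, \emph{Knots are determined by their complements}, J. Amer. Math. Soc. 2 (1989), 371--415.

\bibitem[Go22]{Go22} S. Gou\"ezel, \emph{Exponential bounds for random walks on hyperbolic spaces without moment conditions}, Tunis. J. Math. 4 (2022), 635--671.

\bibitem[Ha20]{Ha20} A. Hadari, \emph{Homological eigenvalues of lifts of pseudo-Anosov mapping classes to finite covers}, Geom. Topol. 24 (2020), 1717--1750.

\bibitem[KM12]{KM12} J. Kahn and V. Markovic, \emph{Immersing almost geodesic surfaces in a closed hyperbolic three manifold}, Ann. of Math. 175 (2012), 1127--1190.

\bibitem[Ka79]{Ka79} A. Kawauchi, \emph{The invertibility problem on amphicheiral excellent knots}, Proc. Japan Acad. Ser. A 55 (1979), 399--402.

\bibitem[Ka89a]{Ka89a} A. Kawauchi, \emph{An imitation theory of manifolds}, Osaka J. Math. 26 (1989), 447--464.

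\bibitem[Ka89b]{Ka89b} A. Kawauchi, \emph{Almost identical imitations of $(3,1)$--dimensional manifold pairs}, Osaka J. Math. 26 (1989), 743--758.

\bibitem[KMc18]{KMc18} S. Kojima and G. McShane, \emph{Normalized entropy versus volume for pseudo-Anosovs}, Geom. Topol. 22 (2018), 2403--2426.

\bibitem[Li20]{Li20} Y. Liu, \emph{Virtual homological spectral radii for automorphisms of surfaces}, J. Amer. Math. Soc. 33 (2020), 1167--1227.

\bibitem[Li23]{Li23} Y. Liu, \emph{Finite-volume hyperbolic 3--manifolds are almost determined by their finite quotient groups}, Invent. Math. 231 (2023), 741--804.

\bibitem[Mc13]{Mc13} C. T. McMullen, \emph{Entropy on Riemann surfaces and the Jacobians of finite covers}, Comment. Math. Helv. 88 (2013), 953--964.

\bibitem[Sc78]{Sc78} P. Scott, \emph{Subgroups of surface groups are almost geometric}, J. London Math. Soc. 17 (1978), 555--565.

\bibitem[SW06]{SW06} D. S. Silver and S. G. Williams, \emph{Twisted Alexander polynomials detect the unknot}, Algebr. Geom. Topol. 6 (2006), 1893--1901.

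\bibitem[Th79]{Th79} W. P. Thurston, \emph{The geometry and topology of three-manifolds}, Princeton lecture notes, 1979.

\bibitem[Th86]{Th86} W. P. Thurston, \emph{Hyperbolic structures on 3--manifolds, II: Surface groups and 3--manifolds which fiber over the circle}, arXiv:math/9801045.

\bibitem[Tu01]{Tu01} V. Turaev, \emph{Introduction to combinatorial torsions}, Birkh\"auser, 2001.

\bibitem[Wh87]{Wh87} W. Whitten, \emph{Knot complements and groups}, Topology 26 (1987), 41--44.

\bibitem[Xu26]{Xu26} X. Xu, \emph{Profinite rigidity in lattices of $\mathrm{PSL}(2,\mathbb C)$}, arXiv:2608.07350.

\end{thebibliography}
\end{document}
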